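\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\ip[2]{\langle{#1},{#2}\rangle}
\newcommand\pl{\partial}
\newcommand\dd{\mathrm{d}}
\newcommand\ep{\varepsilon}
\newcommand\BR{\mathbb{R}}
\newcommand\BN{\mathbb{N}}
\newcommand\CA{\mathcal{A}}
\newcommand\CE{\mathcal{E}}
\newcommand\CG{\mathcal{G}}
\newcommand\CK{\mathcal{K}}
\newcommand\CL{\mathcal{L}}
\newcommand\CV{\mathcal{V}}
\newcommand\fa{\mathfrak{a}}
\newcommand\bn{\overline{\nabla}}
\newcommand\Ric{\mathrm{Ric}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
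\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Generic mean curvature flows and their stable limits]{Generic mean curvature flows in closed manifolds and their stable limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed Riemannian manifold of dimension between three and seven. We prove that the mean curvature flow of almost every level set of a smooth function on $M$, continued through its singularities, either disappears or becomes smooth after a finite time. In the second case each of its components converges smoothly to a stable minimal hypersurface. No assumption is made on the metric. In every dimension, the same conclusion holds in a tubular neighborhood of a strictly stable minimal hypersurface, with no bound on the slope or the area of the initial hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

Tsai and Wang \cite{TW} proved that a compact, oriented minimal submanifold which satisfies a pointwise condition, called strong stability, attracts the mean curvature flow of every submanifold that is $C^1$ close to it. Lotay and Schulze \cite{LS} extended this to weak flows of homologous cycles in a tubular neighborhood, provided their mass is less than twice the volume of the minimal submanifold. Like the theorem of Simon \cite{Si}, these results describe the flow near a given local minimizer of volume. For a gradient flow one expects much more: a typical trajectory, wherever it starts, should end at a stable critical point. This paper proves that statement for hypersurfaces.

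There are three obstacles. First, the flow passes through singularities, and its limits as $t\to\infty$ are a priori only stationary varifolds. Second, a smooth limit may be attained with multiplicity, the sheets being joined by small necks. Third, the limit might depend on the sequence of times.

Let $(M^{n+1},g)$ be a closed Riemannian manifold and let $f\in C^\infty(M)$. Denote by $\Gamma^s_t$ the level set flow \cite{ES1,CGG,I1} of $\Gamma^s_0=\{f=s\}$. It is the canonical continuation of the mean curvature flow through singularities. For a closed, connected, embedded minimal hypersurface $\Sigma$, let $\lambda_1(\Sigma)$ be the lowest eigenvalue of $-\Delta-|A|^2-\Ric(\nu,\nu)$ on functions. We call $\Sigma$ \emph{stable} if $\lambda_1(\Sigma)\geq0$, and \emph{strictly stable} if $\lambda_1(\Sigma)>0$. If $\Sigma$ is one-sided, these are the usual conditions on its two-sided double cover. Connected hypersurfaces are said to \emph{converge smoothly} to $\Sigma$ if they are the images of normal graphs of functions tending to zero in $C^\infty$. The graphs are taken over $\Sigma$, or over the double cover when $\Sigma$ is one-sided.

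There are two main results. The first one is global.

\begin{thmA}
Let $(M^{n+1},g)$ be a closed Riemannian manifold with $3\leq n+1\leq7$, and let $f\in C^\infty(M)$. For almost every $s\in\BR$ there is a $T<\infty$ such that, for $t\geq T$, the set $\Gamma^s_t$ is either empty or a smooth, closed, embedded hypersurface moving by mean curvature. As $t\to\infty$, each of its components converges smoothly to a stable minimal hypersurface.
\end{thmA}

Let $\Gamma$ be any closed, embedded, two-sided hypersurface, and take $f$ to be the squared distance to $\Gamma$ near $\Gamma$. The theorem then applies to almost every nearby parallel hypersurface. Thus an arbitrarily small perturbation of the initial condition makes the flow eventually smooth and convergent, or extinct.

The second result holds in all dimensions. A strongly stable hypersurface is one with $|A|^2+\Ric(\nu,\nu)<0$, so it is strictly stable. In codimension one and for generic initial data, the next theorem therefore removes both the $C^1$ closeness of \cite{TW} and the mass bound of \cite{LS}.

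\begin{thmB}
Let $\Sigma$ be a strictly stable minimal hypersurface of a closed Riemannian manifold $M$. Then $\Sigma$ has a neighborhood $U$ with the following property. For every $f\in C^\infty(M)$ and almost every $s$ with $\Gamma^s_0\subset U$, the set $\Gamma^s_t$ is empty or smooth for large $t$, and each of its components converges smoothly and exponentially to $\Sigma$.
\end{thmB}

Both theorems are proved in \S\ref{sec_conv}. Different components may have the same limit, and nothing is asserted about the singularities before the time $T$.

Here is how Theorem A relates to earlier work. For embedded curves on surfaces, Grayson \cite{Gr} proved that the flow either shrinks to a point or has curvature tending to zero. For \emph{mean convex} hypersurfaces, White \cite{W1} proved convergence to a stable minimal hypersurface, and the convergence is smooth in the above dimensions. For $n=2$, Mramor and Sun \cite{MS} used the multiplicity one theorem of Bamler and Kleiner \cite{BK} to show that the limits are smooth minimal surfaces, possibly with multiplicity. They also obtained stable limits, again possibly with multiplicity, for piecewise flows which are perturbed at later times. Chen and Sun \cite{CS} constructed connected smooth flows in closed manifolds which converge with multiplicity two. To our knowledge, the eventual smoothness in Theorem A is new even for $n=2$, and for $n\geq3$ the regularity of the limits was not known for general initial data. The exceptional set of values of $s$ cannot be dropped, as an unstable minimal hypersurface shows.

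The proof uses no regularity theory at finite times. Neighboring level sets give a positive solution $w=1/|\nabla u|$ of the linearized flow, where $u$ is the level set function. For almost every level, $w$ cannot grow exponentially. This is the mechanism behind Hirsch's generic convergence theorem for monotone dynamical systems \cite{Hi}, and behind the one-sided perturbations of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS}. In \S\ref{sec_limit} we follow the distribution of $\log w$, and deduce that the limits along a set of times of positive density satisfy the hypotheses of Wickramasekera's regularity theorem \cite{Wi}. In \S\ref{sec_further} we show that, at most of these times, $|\nabla u|$ is small wherever the level sets are tilted relative to the limit. Together with an $L^1$ estimate of Evans and Spruck \cite{ES3}, this separates the sheets for most levels. The convergence then follows from local regularity and barriers.

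\section{The level set flow and its approximation}\label{sec_flow}

\subsection{Notations and basic properties}

Let $u$ be the viscosity solution of the level set equation with $u(\cdot,0)=f$, so that $\Gamma^s_t=\{u(\cdot,t)=s\}$. We use the following standard facts \cite{ES1,I1,I2,HW}.
\begin{enumerate}
\item For a closed interval $I$, the sets $\{u(\cdot,t)\in I\}$, $t\geq T$, form the level set flow of $\{u(\cdot,T)\in I\}$. The level set flow of a compact set depends only on that set, and agrees with the smooth flow as long as the latter exists.
\item Disjoint compact sets have disjoint level set flows, and the flow of their union is the union of their flows.
\end{enumerate}
By Sard's theorem it suffices to consider $s$ in the interior of a fixed compact interval $I_0$ of regular values of $f$. Let $\Lambda$ be larger than the areas of the corresponding level sets. After changing $f$ away from $f^{-1}(I_0)$, we may assume that $f$ is a Morse function. Constants $C$ and $c>0$ may depend on $M$, $f$, $I_0$ and any reference hypersurface that has been fixed. They never depend on time.

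For $0<\ep\leq1$, let $u^\ep$ solve
\[
\pl_tu^\ep=W\dv\frac{\nabla u^\ep}{W}~,\qquad W=\sqrt{\ep^2+|\nabla u^\ep|^2}~,\qquad u^\ep(\cdot,0)=f~.
\]
It is smooth for all time, and $u^\ep\to u$ locally uniformly \cite{ES1,I1}. The graphs
\[
N^{\ep,s}_t=\{(x,z)\in M\times\BR~:~u^\ep(x,t)=s+\ep z\}
\]
move by mean curvature. A change of $s$ translates them in $z$. Their unit normal is $\nu=(\nabla u^\ep,-\ep)/W$, their second fundamental form is denoted by $A$, and $H=\tr A=\dv(\nabla u^\ep/W)$. On the graphs, $\nabla$ and $\Delta$ are intrinsic, and $\pl_t$ is the derivative along the normal motion. The ambient gradient is denoted by $\bn$. Since $\pl_z$ is a Killing field, $w=1/W$ satisfies
\begin{equation}\label{jacobi}
\CL w=0~,\qquad\text{where}\quad\CL=\pl_t-\Delta-|A|^2-\Ric(\nu,\nu)~.
\end{equation}
The area element of the graph is $\ep^{-1}W\,\dd x$. The estimates in the next lemma are due to Evans and Spruck \cite{ES1,ES3}.

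\begin{lem}\label{lem_ES}
We have $W\leq Ce^{Ct}$, $|H|\leq C/W$, and $\int_M(W+|H|)\,\dd x\leq C$.
\end{lem}

\begin{proof}
The first bound follows from \eqref{jacobi} and the maximum principle. In the rest of this proof, $\pl_t$ is taken at a fixed point of $M$. The function $\pl_tu^\ep=WH$ solves a parabolic equation with no zeroth order term, and is initially bounded by $C|\nabla^2f|$. Next, $\frac{\dd}{\dd t}\int W=-\int H^2W\leq0$. Finally, $\pl_tH=\dv(a\nabla(WH))$ for a positive definite tensor $a$. Since $WH$ and $H$ have the same sign, Kato's inequality shows that $\int|H|\,\dd x$ is non-increasing. Initially $|H|\leq C/|\nabla f|$, which is integrable because $f$ is Morse.
\end{proof}

Call $s\in\operatorname{int}I_0$ \emph{ordinary} if $\{u=s\}$ has measure zero in space-time, and $s$ is not the value of $u$ at a local maximum or minimum in $M\times(0,\infty)$. All but countably many $s$ are ordinary. We often make statements ``for $(s',\ep)$ near $(s,0)$''. They refer to a bounded range of $t$ and $z$, on which the neighborhood of $(s,0)$ may depend.

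Let $s$ be ordinary. Since $\ip{\nu}{\pl_z}^2\leq\ep w$, we have
\begin{equation}\label{vertical}
\int_0^{T'}\!\!\int_{N^{\ep,s'}_t\cap\{|z|\leq Z\}}\ip{\nu}{\pl_z}^2\leq\big|\{|u^\ep-s'|\leq\ep Z,\ t\leq T'\}\big|\to0
\end{equation}
as $(s',\ep)\to(s,0)$. For $\eta=\eta(z)$ smooth with compact support, the first variation formula then gives
\begin{equation}\label{mass}
\int_{N^{\ep,s'}_{t_2}}\eta^2+\frac12\int_{t_1}^{t_2}\!\!\int_{N^{\ep,s'}_t}\eta^2H^2\leq\int_{N^{\ep,s'}_{t_1}}\eta^2+o(1)~.
\end{equation}
In particular, $\int\eta^2\leq\Lambda\|\eta\|^2$ at each time, where $\|\eta\|^2=\int_\BR\eta^2\,\dd z$. By Huisken's monotonicity formula \cite{Hu}, the area ratios in balls of bounded radius are at most $C$ for $t\geq1$ and $(s',\ep)$ near $(s,0)$. From now on $\eta$ is a fixed cut-off function which equals $1$ on $[-3,3]$ and is supported in $[-4,4]$.

\subsection{Pieces and their limits}

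\begin{defn}
A \emph{piece} of the level $s$ is the level set flow $X=(X_t)_{t\geq T}$ of an open and closed subset of $\Gamma^s_T$, where $T\geq1$. It is \emph{immortal} if it is never empty. It is \emph{prime} if it is immortal and does not contain two disjoint immortal pieces.
\end{defn}

After increasing $T$ to an integer, we can find a closed interval $I$ with $s$ in its interior, and an open set $O\subset M\times[T,\infty)$, such that
\[
X=O\cap\{u=s\}~,\qquad\pl O\cap\{u\in I\}=\emptyset~.
\]
To see this, cut out $X_T$ by a finite union of balls from a countable base, whose boundary misses $\Gamma^s_T$. Take $I$ short with rational endpoints, and apply (ii) to $\{u(\cdot,T)\in I\}$. We call $(O,I)$ an \emph{isolating pair}. The construction shows that countably many isolating pairs serve all pieces of all levels. Once a piece is fixed, $N_t$ denotes the part of $N^{\ep,s'}_t$ over $O_t$. For $(s',\ep)$ near $(s,0)$ it is a properly embedded smooth flow, and it satisfies \eqref{mass}.

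Let $s$ be ordinary. Any sequence $\ep_j\to0$ has a subsequence along which $N^{\ep_j,s}_t$ converges, for every $t$, to an integral Brakke flow $\mu_t$ \cite[\S7]{I2}. Let $\mu^X_t$ be its part over $O_t$, and put $\fa_X(t)=\int\eta^2\,\dd\mu^X_t$.

\begin{lem}\label{lem_piece}
With the above notations, the following statements hold.
\begin{enumerate}
\item For $t>T$, the space-time support of $\mu^X$ is $X\times\BR$. The function $\fa_X$ is non-increasing, and $\fa_X(t)\geq c$ if $X_{t+1}\neq\emptyset$.
\item Let $X$ be immortal and let $t_i\to\infty$. Along a subsequence, $\mu^X_{t_i+t}$ converges for every $t$ to a stationary integral varifold $\CV$ which is independent of $t$. Its support is $\Sigma\times\BR$ for a non-empty compact set $\Sigma$, and $X_{t_i+t}\to\Sigma$ in the Hausdorff distance, locally uniformly in $t$.
\item For large $t$, the level $\Gamma^s_t$ is a finite disjoint union of prime pieces.
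\item Let $X$ be prime and let $t$ be large. If $X_t$ is split into two disjoint compact sets, one of them disappears by the time $t+1$. In particular, the sets $\Sigma$ in {\rm(ii)} are connected.
\end{enumerate}
\end{lem}

We call $\Sigma$ a \emph{limit of $X$} along the times $t_i$.

\begin{proof}
(i) The function $u-s$ takes both signs near each point of $X$. Hence every point of $X\times\BR$ is a limit of points of the smooth flows. By the monotonicity formula such a point lies in the support of $\mu^X$, and there is a definite amount of mass near it slightly earlier. The reverse inclusion is clear, and $\fa_X$ is non-increasing by \eqref{mass}.

(ii) The translated flows subconverge to an integral Brakke flow. By \eqref{mass}, applied to arbitrary cut-off functions of $z$, the limit has $H=0$ and loses no mass. Brakke's inequality then shows that it is static. The supports converge by the monotonicity formula.

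(iii) By (i), the number of disjoint immortal pieces is bounded. Take a family with the largest possible number.

(iv) One of the two sets disappears eventually. If it survives until the time $t+1$, then $\fa_X$ drops by at least $c$ after the time $t$. This is impossible for large $t$, since $\fa_X$ converges.
\end{proof}

\section{Local geometry near a minimal hypersurface}\label{sec_local}

\subsection{Almost stable hypersurfaces}\label{sec_compact}

Let $\CK_0$ be the set of closed, connected, embedded minimal hypersurfaces with area at most $\Lambda$ and $\lambda_1\geq-1$. If $n\leq6$, then $\CK_0$ is compact for smooth convergence. Indeed, for $\Sigma\in\CK_0$ the product $\Sigma\times(-1,1)$ is stable in $M\times(-1,1)$, because $\pi^2/4>1$. By the theorem of Schoen and Simon \cite{SS}, a sequence of such products subconverges smoothly, with multiplicity, away from a discrete singular set. That set is invariant under translations in $z$, so it is empty. A connected embedded multi-graph has one sheet, or two sheets over a one-sided base. The function $\lambda_1$ is continuous on $\CK_0$.

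\subsection{Two weight functions}

Let $\Sigma$ be a closed, connected, embedded minimal hypersurface. Let $d$ be the locally defined signed distance to $\Sigma$, let $e=\bn d$, and let $U_h=\{|d|<h\}$. For a mean curvature flow $N_t$ in $U_h\times\BR$, set
\[
\alpha=\ip{\nu}{e}~,\qquad\tau=|e^T|=\sqrt{1-\alpha^2}~,
\]
where $e^T$ is the tangential part of $e$. We call $\tau$ the \emph{tilt}. The functions $d^2$, $\alpha^2$ and $\tau$ are well defined even if $\Sigma$ is one-sided.

The formula $\pl_t\nu=\nabla H$ and the Codazzi equation give
\begin{equation}\label{alpha}
\nabla\alpha=A(e^T)+O(\tau)~,\qquad(\pl_t-\Delta)\alpha=\alpha|A|^2-2\ip{A}{\bn e}+b(x,\nu)~,
\end{equation}
where $b$ is a smooth function determined by $g$ and $e$. The static flow $\Sigma\times\BR$ shows that $b=|A_\Sigma|^2$ where $d=0$ and $\nu=e$. For a function $\Psi(\alpha)$, it follows that
\begin{equation}\label{Psi}
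(\pl_t-\Delta-|A|^2)\Psi=(\alpha\Psi'-\Psi)|A|^2-\Psi''|\nabla\alpha|^2+\Psi'\,\big(b-2\ip{A}{\bn e}\big)~.
\end{equation}
For an ambient function $\psi(x)$ one has $(\pl_t-\Delta)\psi=-\tr_{TN}\Hess\psi$. Hence
\begin{equation}\label{dist}
(\pl_t-\Delta)d^2\leq-2\tau^2+C|d|~.
\end{equation}

The first weight detects the eigenvalue $\lambda_1(\Sigma)$.

\begin{lem}\label{lem_eigen}
For every $\lambda>\lambda_1(\Sigma)$ there are $h,c>0$ and a smooth positive function $P(x,\nu)$ such that $\CL P\leq\lambda P-c|A|^2$ along every mean curvature flow in $U_h\times\BR$.
\end{lem}

\begin{proof}
Let $\varphi>0$ be the first eigenfunction of $\Sigma$, extended to be constant along normal geodesics. Let $\Psi=\sqrt{1-k\alpha^2}$ with $0<k<1$. Then $\alpha\Psi'-\Psi=-1/\Psi$ and $\Psi''=-k/\Psi^3$. By \eqref{Psi}, $\CL(\varphi\Psi)$ is a quadratic polynomial in $A$ whose coefficients are continuous in $(x,\nu)$. Its quadratic part is at most $-(1-k)\varphi\Psi^{-3}|A|^2$. Where $d=0$ and $\nu=e$, we have $\Psi^2=1-k$ and
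\begin{align*}
\CL(\varphi\Psi)&=-\Psi\big(\Delta_\Sigma\varphi+\Ric(e,e)\varphi\big)-\frac\varphi\Psi\big((1-k)|A|^2+k|A-A_\Sigma|^2\big)\\
&\leq\big(\lambda_1(\Sigma)+(1-k)|A_\Sigma|^2\big)\varphi\Psi~.
\end{align*}
Choose $k$ close to $1$, and then $c$ small. The function
\[
R(x,\nu)=\sup_A\big[\CL(\varphi\Psi)-\lambda\varphi\Psi+c|A|^2\big]
\]
is then continuous, and negative where $d=\tau=0$. Choose $B$ so large that $R-2B\tau^2<0$ where $d=0$. By \eqref{dist}, $P=\varphi\Psi+Bd^2$ has the required property when $h$ is small.
\end{proof}

The second weight detects tilting. The inequality for $\tau$ is a parabolic form of one used by Schoen and Simon \cite{SS}. The idea of subtracting a small constant from $\tau$ comes from Bellettini \cite{Be}. Put $\tau_0=\frac1{20(n+1)}$.

\begin{lem}\label{lem_tilt}
Let $\psi(x,t)$ be smooth with $-3\tau_0\leq\psi\leq-\tau_0$. Wherever $\tau+\psi>0$,
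\[
\CL(\tau+\psi)\leq-\tau_0|A|^2+H^2+C+(\pl_t-\Delta)\psi~.
\]
\end{lem}

\begin{proof}
At such a point $\tau\geq\tau_0$. Let $e_1=e^T/\tau$. By \eqref{alpha} and \eqref{Psi} with $\Psi=\tau$,
\[
(\pl_t-\Delta-|A|^2)\tau\leq-\tau^{-1}Q+C(1+|A|)~,\qquad Q=|A|^2-|A(e_1)|^2~.
\]
We have $|A|^2\leq2Q+A_{11}^2$ and $A_{11}^2\leq2H^2+2nQ$. Thus $-\tau^{-1}Q\leq-Q\leq-10\tau_0|A|^2+H^2$. The term $-|A|^2\psi$ is at most $3\tau_0|A|^2$, and the lemma follows.
\end{proof}

\subsection{A maximum principle}

Fix a piece $X$ of an ordinary level $s$ and an open set $U\subset M$. Let $P(x,\nu,t)$ be continuous for $x\in\overline U$, and smooth with bounded derivatives on $\{P>0\}$. Define
\[
L_P(t)=\limsup_{(s',\ep)\to(s,0)}\ \sup\big\{P_+W~:~x\in O_t\cap\overline U,\ u^\ep(x,t)=s'\big\}~,
\]
where the supremum of the empty set is $0$. Write $L(t)$ when $U=M$ and $P=1$.

\begin{lem}\label{lem_max}
Let $m_0,c>0$ and $\lambda\in\BR$. Suppose that the following holds for $(s',\ep)$ near $(s,0)$ and $t\in[t_1,t_2]$. At every $x\in O_t\cap\overline U$ with $u^\ep=s'$ and $PW>m_0$, one has $x\in U$ and $\CL P\leq\lambda P-c|A|^2$. Then
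\[
L_P(t_2)\leq\max\big\{e^{\lambda(t_2-t_1)}L_P(t_1),\ e^{\lambda_+(t_2-t_1)}m_0\big\}~.
\]
\end{lem}

\begin{proof}
Let $\chi$ be a cut-off function with small support which equals $1$ near $s$. On the graph, $\chi(u^\ep)=\chi(s+\ep z)$, so its first and second ambient derivatives are $O(\ep)$. Let $m(t)$ be the maximum of $\chi P_+W$ over $O_t\cap\overline U$. If $m(t)>m_0$, it is attained at an interior point, where
\[
\CL(\chi P)\leq\chi\,(\lambda P-c|A|^2)+O(\ep)(1+|A|)~.
\]
By Lemma \ref{lem_ES}, both $\chi$ and $P$ are bounded below at this point, independently of $\ep$. So the right hand side is at most $(\lambda+o(1))\chi P$. By \eqref{jacobi},
\[
(\pl_t-\Delta)\frac{\chi P}w=\frac{\CL(\chi P)}w+2\Big\langle\nabla\log w,\nabla\frac{\chi P}w\Big\rangle~.
\]
Hence $m'\leq(\lambda+o(1))m$ whenever $m>m_0$. Let $\ep\to0$, and then shrink the support of $\chi$.
\end{proof}

The case $P=1$ gives
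\begin{equation}\label{Lgrowth}
L(t_2)\leq e^{C(t_2-t_1)}L(t_1)~.
\end{equation}

\section{The growth of the gradient and the smoothness of limits}\label{sec_limit}

Let $\zeta$ be either $\log W$ or $\log W+3\log(1+t)$. By \eqref{jacobi},
\[
(\pl_t-\Delta)\zeta\leq-|\nabla\zeta|^2-|A|^2+C~.
\]
Let $\Phi\geq0$ be a function of $\zeta$ with derivative $\omega\geq0$, and let $\phi$ be a compactly supported function on $M\times\BR$. Integration by parts gives
\begin{align}\label{entropy}
\begin{split}
\frac{\dd}{\dd t}\int_{N_t}\phi^2\Phi\leq\int_{N_t}\Big[&2\omega|\phi||\nabla\phi||\nabla\zeta|-(\omega+\omega')\phi^2|\nabla\zeta|^2\\
&+\omega\phi^2(C-|A|^2)-\Phi\big(2\phi H\ip{\bn\phi}{\nu}+\phi^2H^2\big)\Big]~.
\end{split}
\end{align}
On a time interval of length $K$, this becomes a stability inequality if $\omega\approx1$ on most of $N_t$ while $\Phi\leq CK$. The values of $\zeta$ may be spread over a range much longer than $K$. The main point below is that most of them lie in boundedly many intervals of length $CK$.

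\begin{prop}\label{prop_limit}
Let $2\leq n\leq6$. There is a constant $C_1$ such that the following holds for almost every $s\in I_0$. For every prime piece $X$ and every $\gamma\in(0,1)$, there is a set $\CG\subset\BN$ of positive lower density such that every limit of $X$ along $\CG$ is a smooth, connected, embedded minimal hypersurface with area at most $\Lambda$ and $\lambda_1\geq-C_1\gamma$.
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $s$.} For every $\ep$ and $t$,
\[
\int_\BR\Big(\int_{N^{\ep,s}_t}\eta^2w\Big)\dd s=\|\eta\|^2\operatorname{vol}(M)~.
\]
By Fatou's lemma, almost every ordinary $s$ admits a sequence $\ep_j\to0$ with
\begin{equation}\label{wbound}
\sup_j\int_0^\infty(1+t)^{-2}\Big(\int_{N^{\ep_j,s}_t}\eta^2w\Big)\dd t<\infty~.
\end{equation}
Fix such an $s$, and use this sequence to define $\mu$. Write $N^j_t$ for the smooth flows which approximate $X$, and let $\zeta=\log W+3\log(1+t)$.

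By Lemma \ref{lem_piece}(i), $\liminf_j\int_{N^j_t}\eta^2w\geq c/L(t)$. Integrate over $[i,i+1]$, and use \eqref{Lgrowth} and \eqref{wbound}. This gives
\begin{equation}\label{Llower}
\log L(i)\geq-2\log i-O(1)~.
\end{equation}

\emph{Step 2: most values of $\zeta$ carry a definite mass.} We claim that there is a constant $a>0$ with the following property. Let $K\geq1$ and
\[
\CE=K^{-1}|\nabla\zeta|\,1_{\{\zeta>0\}}+|H|~.
\]
Then all points $p\in N^j_t\cap\{|z|<1,\ \zeta\geq K\}$, except for a set of area at most $C\int\eta^2\CE$, satisfy
\begin{equation}\label{heavy}
\int_{\{|\zeta-\zeta(p)|<K\}}\eta^2>2a~.
\end{equation}
Embed $M$ isometrically in a Euclidean space. By the Vitali covering lemma and the bound on area ratios, all $p$ outside such a set satisfy $\int_{B_r(p)}\CE\leq r^{n+1}$ for every $r\leq1$. Let $\xi=(1-|\zeta-\zeta(p)|/K)_+$. The monotonicity formula with a weight \cite[\S17--18]{SiGMT} gives
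\[
\frac{\dd}{\dd r}\Big(r^{-n-1}\int_{B_r(p)}\xi\Big)\geq-r^{-n-1}\int_{B_r(p)}(\CE+C)\geq-C~.
\]
Since $\xi(p)=1$, the claim follows by integrating up to a small fixed radius.

\emph{Step 3: the choice of times.} Fix $k_0$ with $k_0a>\Lambda\|\eta\|^2$. Let $\zeta^*$ be the decreasing rearrangement of $\zeta_+$ with respect to $\eta^2$ times the area measure of $N^j_t$, extended by zero. Put $F^j_0=0$, and for $1\leq k\leq k_0$ put
\[
F^j_k(t)=\int_0^{ka}\zeta^*=\min_{\ell\geq0}\Big(ka\ell+\int_{N^j_t}\eta^2(\zeta-\ell)_+\Big)~.
\]
Apply \eqref{entropy} with $\phi=\eta$ and with smooth convex approximations of $\Phi=(\zeta-\ell)_+$. The last term is at most $\Phi\,\eta'^2\ip{\nu}{\pl_z}^2$, whose integral tends to zero by \eqref{vertical} and Lemma \ref{lem_ES}. Thus, as $j\to\infty$,
\begin{align}
F^j_k(t_2)&\leq F^j_k(t_1)+C(t_2-t_1)+o(1)~,\label{Fgrowth}\\
\frac12\int_{t_1}^{t_2}\!\!\int_{\{\zeta>0\}}\eta^2|\nabla\zeta|^2&\leq F^j_{k_0}(t_1)-F^j_{k_0}(t_2)+C(t_2-t_1)+o(1)~.\label{Fgrad}
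\end{align}
Pass to a subsequence so that $F^j_k(i)$ converges to some $F_k(i)\geq0$ for every integer $i\geq T$. Define
\[
\Xi(i)=\log L(i)+\gamma\sum_kF_k(i)+\gamma i~,\qquad\CG=\{i~:~\Xi(i')\geq\Xi(i)\text{ for all }i'\geq i\}~.
\]
By \eqref{Lgrowth} and \eqref{Fgrowth}, $\Xi(i+1)\leq\Xi(i)+C$. The function $\min_{i'\geq i}\Xi(i')$ is at least $\gamma i-o(i)$ by \eqref{Llower}. It increases from $i$ to $i+1$ only if $i\in\CG$, and then by at most $C$. Hence $\CG$ has lower density at least $\gamma/C$. (This is the argument of Pliss's lemma \cite{Pl}.) For $i\in\CG$ and $K\in\BN$, the same two growth bounds give
\begin{equation}\label{good}
\log L(i+K)\geq\log L(i)-C_1\gamma K~,\qquad|F_k(i+K)-F_k(i)|\leq C_\gamma K~.
\end{equation}

\emph{Step 4: smoothness.} Let $\Sigma$ be a limit of $X$ along a sequence of $i\in\CG$, and let $\CV$ be the corresponding varifold. Fix an integer $K\geq2$. For each $i$ choose $j=j(i)$ so large that the errors above are negligible on $[i,i+K]$, and that $N^j_t\to\CV$ for $t\in[i,i+K]$. In this step $o(1)$ refers to $i\to\infty$, and $C_\gamma$ does not depend on $K$. By \eqref{mass} and \eqref{wbound},
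\begin{equation}\label{small}
\int_i^{i+K}\!\!\int\eta^2(H^2+e^{-\zeta})=o(1)~.
\end{equation}
By \eqref{Fgrowth}, \eqref{Fgrad} and \eqref{good},
\begin{equation}\label{window}
\sup_{t\in[i,i+K]}|F^j_k(t)-F_k(i)|+\int_i^{i+K}\!\!\int_{\{\zeta>0\}}\eta^2|\nabla\zeta|^2\leq C_\gamma K~.
\end{equation}

Suppose that $\zeta(p)\geq K$ and that $p$ satisfies \eqref{heavy}. Then $|\zeta^*-\zeta(p)|<K$ on one of the intervals $[(k-1)a,ka]$. Thus $\zeta(p)$ is within $K$ of $(F^j_k(t)-F^j_{k-1}(t))/a$. By \eqref{window}, there is a union $J$ of $k_0$ intervals of length $C_\gamma K$ which contains $\zeta(p)$ for all such $p$ and all $t\in[i,i+K]$. Put
\[
\omega=\exp\big(-\operatorname{dist}(\zeta,J)/K\big)~,\qquad\Phi=\int_{-\infty}^\zeta\omega~.
\]
Then $|\omega'|\leq\omega/K$ and $0\leq\Phi\leq C_\gamma K$. Integrating \eqref{entropy} gives, for $\phi\in C^1_c(M\times(-1,1))$,
\begin{equation}\label{stab}
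\frac1K\int_i^{i+K}\!\!\int\omega|A|^2\phi^2\leq\int\Big(\frac K{K-1}|\bn\phi|^2+C_\gamma\phi^2\Big)\dd\CV+o(1)~.
\end{equation}
With $\phi=\eta$, and half of the gradient term retained, it also gives $\iint\omega\eta^2|\nabla\zeta|^2\leq C_\gamma K$. Together with Step 2, \eqref{small} and \eqref{window}, this implies that
\begin{equation}\label{weights}
\frac1K\int_i^{i+K}\!\!\int_{\{|z|<1\}}\big(H^2+(1-\omega)+|\nabla\omega|\big)\leq\frac{C_\gamma}K+o(1)~.
\end{equation}

Now let $K\to\infty$ slowly with $i$. Add $\sqrt K$ times \eqref{weights} to \eqref{stab}, and choose a time at which the resulting spatial integral does not exceed its average. The hypersurfaces at these times satisfy the hypotheses of Lemma \ref{lem_reg} in the appendix. Therefore $\Sigma$ is a smooth embedded minimal hypersurface. It is connected by Lemma \ref{lem_piece}(iv), and its area is at most $\Lambda$ by \eqref{mass}.

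\emph{Step 5: the eigenvalue.} Let $\lambda>\lambda_1(\Sigma)$, and take $h$ and $P$ from Lemma \ref{lem_eigen}. For each $K$, the piece lies in $U_h$ during $[i,i+K]$ when $i$ is large. Lemma \ref{lem_max}, with $m_0\to0$, gives $L(i+K)\leq C_Pe^{\lambda K}L(i)$, where $C_P=\max P/\min P$. Since $K$ is arbitrary, \eqref{good} forces $\lambda\geq-C_1\gamma$.
\end{proof}

\section{Further estimates needed for the convergence theorem}\label{sec_further}

In this section $n$ is arbitrary, and $\CK$ is a compact family of closed, connected, embedded minimal hypersurfaces. The limits found above may have multiplicity, and the aim is to separate the sheets.

For each $\Sigma\in\CK$ choose $h>0$ so small that the following statements hold.
\begin{enumerate}
\item[(a)] The weight $P=\tau-2\tau_0+\tau_0d^2/h^2$ satisfies $\CL P\leq-\tau_0|A|^2+H^2-1$ wherever $|d|\leq h$ and $P>0$. This is possible by Lemma \ref{lem_tilt} and \eqref{dist}.
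\item[(b)] If $\Sigma'\in\CK$ lies in $\overline{U_{h/4}}$, its unit normal is within $\tau_0/2$ of $\pm e$.
\item[(c)] On $U_h$, lengths, areas and volumes differ from those of the product metric by a factor of at most $16/15$.
\end{enumerate}
By compactness there are finitely many such pairs $(\Sigma,h)$ for which every member of $\CK$ lies in one of the sets $U_{h/4}$. We fix them and call them \emph{slabs}. For each slab, $P$ now denotes the weight in (a), and $L_P$ is defined with $U=U_h$.

\subsection{The decay of the tilt}

A piece may leave a slab and return much later. The next lemma controls what happens in between. Its bound does not depend on the size of $W$ inside the slab.

\begin{lem}\label{lem_away}
Let $X$ be a piece of an ordinary level $s$, and suppose that $X_{t_1}\subset U_{h/2}$. Then, for $t_2\geq t_1$,
\[
L_P(t_2)\leq\max\big\{L_P(t_1),\ e^{C(1+t_2-t_1)}\big\}~.
\]
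\end{lem}

\begin{proof}
Let $(s',\ep)$ be near $(s,0)$. Take $\phi=\phi_0(x)\eta(z)$, where $\phi_0$ vanishes on $U_{h/2}$ and equals $1$ near $\pl U_h$. Apply \eqref{entropy} with $\Phi=(\log W)_+$. Since $|H|\leq C/W$, we have $\Phi|H|\leq C$. Since $\phi$ vanishes on $N_{t_1}$, it follows that
\[
\int_{N_t}\phi^2\Phi\leq C(t-t_1)~.
\]
Moreover, $(\pl_t-\Delta)\Phi\leq C$ weakly. The localized monotonicity formula for subsolutions \cite[Chapter 4]{Ec} bounds $\Phi$ at a point of $N_t\cap(\pl U_h\times\{0\})$ by $C+C\int_{N_{t'}}\phi^2\Phi$. Here $t'=\max\{t_1,t-r^2\}$ and $r$ is a small fixed radius. Therefore $W\leq e^{C(1+t_2-t_1)}$ at all such points with $t\leq t_2$.

Let $m_0$ be this bound, with $C$ so large that $W>m_0$ implies $|H|\leq1$. Since $P\leq1$, property (a) shows that Lemma \ref{lem_max} applies with $\lambda=0$.
\end{proof}

\begin{prop}\label{prop_tilt}
Let $X$ be an immortal piece of an ordinary level. Let $\CG\subset\BN$ be a set along which all limits of $X$ belong to $\CK$, and let $\delta>0$. For all $i\in\CG$ outside a set of density zero, there is a slab with
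\[
X_{i+1}\subset U_{h/2}\qquad\text{and}\qquad L_P(i+1)<\delta~.
\]
The slab can be chosen so that $X_i\subset U_{h/4}$.
\end{prop}

\begin{proof}
Every large $i\in\CG$ has $X_i\subset U_{h/4}$ for some slab. So fix a slab, and let $\CG'$ be the set of these $i$. By Lemma \ref{lem_piece}(ii), $X_t\subset U_{h/2}$ during $[i,i+1]$ for large $i\in\CG'$.

We claim that for every $R>1$ and all sufficiently large $i\in\CG'$,
\begin{equation}\label{fast}
L_P(i+1)\leq\max\big\{e^{-R}L_P(i),\ 1/R\big\}~.
\end{equation}
It suffices to prove this along a sequence for which $X_i$ has a limit $\Sigma'\in\CK$. Let $d'$ and $\tau'$ be the distance and the tilt relative to $\Sigma'$. For any $h'>0$ and large $i$, the piece lies in $U=U_{h/2}\cap\{|d'|<h'\}$ during $[i,i+1]$. On $\overline U$, put
\[
P'=P+\frac{\tau_0}2\Big(\frac{d'^2}{h'^2}-1+t-i\Big)~.
\]
Then $P'\leq P$ at $t=i$, and $P'\geq P$ at $t=i+1$. Also, $P'-\tau$ takes values in $[-\frac52\tau_0,-\frac54\tau_0]$. By (b), $\tau'\geq\tau_0/2$ wherever $P'>0$, provided $h'$ is small. Lemma \ref{lem_tilt} and \eqref{dist} then give
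\[
\CL P'\leq-\tau_0|A|^2+H^2-\frac{\tau_0^3}{4h'^2}+\frac C{h'}~.
\]
If $P'W>1/R$, then $W>1/R$ and $|H|\leq CR$. So for small $h'$, Lemma \ref{lem_max} applies to $P'$ with $\lambda=-R$ and $m_0=1/R$. This proves \eqref{fast}.

Let $y=\log_+(2L_P/\delta)$, and take $R>2/\delta$. For consecutive large elements $i<i'$ of $\CG'$, Lemma \ref{lem_away} gives $y(i')\leq y(i+1)+C_\delta(i'-i)$. By \eqref{fast}, either $y(i+1)=0$ or $y(i+1)\leq y(i)-R$. Since $y\geq0$, the set of $i\in\CG'$ with $y(i+1)>0$ has upper density at most $C_\delta/R$. Let $R\to\infty$.
\end{proof}

\subsection{The separation of sheets}\label{sec_sheets}

Fix a slab $(\Sigma,h)$. If $\Sigma$ is one-sided, we lift everything in this subsection to the double cover of $M$ determined by $[\Sigma]\in H_n(M;\mathbb Z_2)$, and keep the same notations. Thus $\Sigma$ is connected and two-sided, and $U_h=\Sigma\times(-h,h)$. We call the segments $\{x\}\times(-h,h)$ \emph{fibers}.

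The next lemma concerns a single function. The idea of controlling the areas of level sets by an $L^1$ bound on a divergence is that of Evans and Spruck \cite{ES4}. The comparison function is given by the play operator from the theory of hysteresis.

\begin{lem}\label{lem_sheet}
Let $\delta$ be small and let $\theta=\sqrt\delta$. Let $v$ be a smooth function on $U_h$ such that $\dd v$ has compact support, and let $Y$ be a smooth vector field on $\overline{U_h}$ with $|Y|\leq1$. Suppose that
\[
|\nabla v|\leq\tfrac54\big(|\pl_dv|+\delta\big)~,\qquad\int_{U_h}\big(|\nabla v|+|\dv Y|\big)\leq C~.
\]
Then there are Borel sets $\CA\subset U_h$ and $Z\subset\BR$ with the following properties.
\begin{enumerate}
\item $\int_{U_h\setminus\CA}\ip{Y}{\nabla v}\leq C\theta$ and $|Z|\leq C\theta^{1/2}$.
\item If $\sigma\notin Z$ and $\Omega$ is a component of $\{|v-\sigma|<\delta\}$, then $v$ is injective on the intersection of $\Omega\cap\CA$ with any fiber.
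\end{enumerate}
\end{lem}

\begin{proof}
\emph{Transport between fibers.} Lift a tangent vector $\xi$ of $\Sigma$ to
\[
\tilde\xi=\xi-\frac{(\xi v)\,\pl_dv}{(\pl_dv)^2+\delta^2}\,\pl_d~.
\]
The hypothesis gives $|\tilde\xi v|\leq4\delta|\xi|$. So a path of length $l$ in $\Sigma$ induces an increasing diffeomorphism between the fibers over its endpoints. This map is the identity near the ends of the fibers, and it changes $v$ by at most $4\delta l$.

\emph{The set $\CA$.} We use the following facts on the play operator \cite[Chapter 2]{BS}. For a Lipschitz function $v$ on $[-h,h]$, there is a unique Lipschitz function $\hat v$ with $\hat v(-h)=v(-h)$ and $|v-\hat v|\leq\theta$, which is locally non-increasing where $v-\hat v<\theta$ and locally non-decreasing where $v-\hat v>-\theta$. The map $v\mapsto\hat v$ commutes with increasing changes of variable. It does not increase Lipschitz constants or distances in the supremum norm.

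Apply it on each fiber. This gives a Lipschitz function $\hat v$ on $U_h$, and the properties just listed show that $|\tilde\xi\hat v|\leq4\delta|\xi|$ almost everywhere. Let $\CA$ be the set where $\pl_d\hat v$ exists and is non-zero. On $\CA$ we have $v-\hat v=\theta\operatorname{sign}(\pl_d\hat v)$, so $\nabla\hat v=\nabla v$ almost everywhere there. Almost everywhere off $\CA$ we have $\pl_d\hat v=0$, and hence $|\nabla\hat v|\leq C\delta$. The divergence theorem gives
\[
\int_{U_h\setminus\CA}\ip Y{\nabla v}\leq C\delta+\int_{U_h}\ip Y{\nabla(v-\hat v)}\leq C\delta+\theta\Big(C+\int_{U_h}|\dv Y|\Big)\leq C\theta~.
\]

Let $q_1<q_2$ be points of $\CA$ on one fiber, and suppose that $v$ oscillates by less than $2\theta$ on $[q_1,q_2]$. We claim that $v(q_1)\neq v(q_2)$. Say $\pl_d\hat v(q_1)>0$. The function $v-\hat v$ cannot pass from $\theta$ to $-\theta$ on this segment, since $\hat v$ is constant while $|v-\hat v|<\theta$. So $\hat v$ is non-decreasing on the segment, and
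\[
v(q_2)=\hat v(q_2)+\theta>\hat v(q_1)+\theta=v(q_1)~.
\]

\emph{The set $Z$.} Let $Z$ be the set of $\sigma$ with $\int_{\{|v-\sigma|<\theta\}}|\nabla v|>\theta^{1/2}$. By Fubini's theorem, $|Z|\leq C\theta^{1/2}$. Let $\sigma\notin Z$, and let $q_1<q_2$ be points of $\Omega$ on one fiber. By the claim, it remains to show that $|v-\sigma|<\theta$ on $[q_1,q_2]$. We prove that $v<\sigma+\theta$; the other bound follows by considering $-v$.

Put $D=1+4\diam\Sigma$. For integers $1\leq m\leq\theta/(4D\delta)$, put
\[
a_m=\sigma+mD\delta~,\qquad b_m=\sigma+\theta-mD\delta~.
\]
Let $k_m(x)$ be the largest number of points on the fiber over $x$ which have $v>b_m$ and are separated from one another by points with $v<a_m$. Transport between fibers shows that $\max_\Sigma k_m\leq\min_\Sigma k_{m+1}$. Since $b_m-a_m\geq\theta/2$, the variation of $v$ on the part of the fiber where $|v-\sigma|<\theta$ is at least $(k_m(x)-1)\theta$. Therefore $\min_\Sigma k_m\leq C\theta^{-1/2}$. The number of indices $m$ is of order $\theta^{-1}$. So for small $\delta$, one of the functions $k_m$ is constant.

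Fix this $m$. At a point $q$ with $v(q)<a_m$, define $k^-(q)$ and $k^+(q)$ in the same way, using the parts of the fiber below and above $q$. Both functions are lower semicontinuous, and $k^-+k^+=k_m$. Hence they are locally constant on $\{v<a_m\}$, which contains $\Omega$. It follows that $k^-(q_1)=k^-(q_2)$, so $v\leq b_m$ on $[q_1,q_2]$.
\end{proof}

Now fix an isolating pair $(O,I)$, an integer time $i$ and a small $\delta$. Let $S_i(\delta)$ be the set of $s\in\operatorname{int}I$ with the following property. For $(s',\ep)$ near $(s,0)$, every $x\in O_i$ with $u^\ep(x,i)=s'$ lies in $U_h$ and satisfies
\begin{equation}\label{cone}
W\leq\tfrac54\big(|\pl_du^\ep|+\delta\big)~.
\end{equation}
The set $S_i(\delta)$ is open. Note that $W\leq|\pl_du^\ep|+\tau W$ and $\tau\leq P+2\tau_0$. So $s\in S_i(\delta)$ whenever the piece $X=O\cap\{u=s\}$ has $X_i\subset U_{h/2}$ and $L_P(i)<\delta$.

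\begin{prop}\label{prop_sheet}
There is a Borel set $E_i(\delta)$ with $|E_i(\delta)|\leq C\delta^{1/4}$, where $C$ is independent of $i$, such that the following holds. For every ordinary $s\in S_i(\delta)\setminus E_i(\delta)$, there is a sequence $\ep_j\to0$ for which $X$ splits at the time $i$ into finitely many pieces $X'$, each with
\[
\fa_{X'}(i)\leq\tfrac32|\Sigma|\,\|\eta\|^2~.
\]
\end{prop}

\begin{proof}
Choose a compact set $S'\subset S_i(\delta)$ with $|S_i(\delta)\setminus S'|\leq\delta$. Choose $\rho\in(0,\delta)$ and a cut-off function $\chi$, compactly supported in $S_i(\delta)$, which equals $1$ on the $\rho$-neighborhood of $S'$. Let $\ep$ be small. Extend the form $\chi(u^\ep)\,\dd u^\ep$ on $O_i$ by zero. It is smooth and closed, and has compact support in $U_h$. So it equals $\dd v$ for a function $v$ which vanishes near $d=-h$.

By \eqref{cone} and Lemma \ref{lem_ES}, Lemma \ref{lem_sheet} applies to $v$ and $Y=\nabla u^\ep/W$. Since $\ip Y{\nabla u^\ep}\geq W-\ep$, it gives
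\begin{equation}\label{inactive}
\int_{O_i\setminus\CA}\chi(u^\ep)\,W\leq C\theta~.
\end{equation}
Let $\Theta(s)=\int_{-\infty}^s\chi$ and $p=\int_\BR\chi$. Modulo $p$, the function $v$ equals $\Theta(u^\ep)$ on $O_i\cap U_h$ and $0$ on the rest of $U_h$, because the two sides have the same differential and agree near $d=-h$. The map $\Theta:S'\to[0,p]$ preserves measure. Hence the set of $s\in S'$ for which $\Theta(s)+p\mathbb Z$ meets $Z$ has measure at most $|Z|$.

Take any other $s\in S'$, and let $\Omega$ be a component of $O_i\cap\{|u^\ep-s|<\rho\}$. On $\Omega$, the functions $v$ and $u^\ep$ differ by a constant. By Lemma \ref{lem_sheet}(ii), $u^\ep$ is injective on the intersection of $\Omega\cap\CA$ with each fiber. Use \eqref{cone} on $\Omega\cap\CA$, and change variables along the fibers. With (c), this gives
\[
\int_{N^{\ep,s}_i\cap(\Omega\times\BR)}\eta^2=\frac1\ep\int_\Omega\eta^2\Big(\frac{u^\ep-s}\ep\Big)W\,\dd x\leq\frac43|\Sigma|\,\|\eta\|^2+r(s)~,
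\]
where
\[
r(s)=\frac1\ep\int_{O_i}\eta^2\Big(\frac{u^\ep-s}\ep\Big)\chi(u^\ep)\big(2\delta+W\,1_{M\setminus\CA}\big)\,\dd x~.
\]
By \eqref{inactive}, $\int r(s)\,\dd s\leq C\theta$. So there is a set $E^\ep$ of measure at most $C\theta^{1/2}$ such that, for $s\in S'\setminus E^\ep$ and every $\Omega$, the integral on the left is at most $\frac32|\Sigma|\,\|\eta\|^2$.

Let $E_i(\delta)$ be the union of $S_i(\delta)\setminus S'$ and $\liminf_jE^{1/j}$. Its measure is at most $C\delta^{1/4}$ by Fatou's lemma. Every $s\in S_i(\delta)\setminus E_i(\delta)$ lies outside $E^{\ep_j}$ for some sequence $\ep_j\to0$. Split the compact set $X_i$ according to the components of $O_i\cap\{|u-s|<\rho/2\}$. For large $j$ each of these components lies in a single $\Omega$, and the proposition follows.
\end{proof}

\section{Convergence of the mean curvature flow}\label{sec_conv}

\subsection{Smooth convergence along a sequence of times}

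\begin{prop}\label{prop_seq}
Let $\CK$ be as in \S\ref{sec_further}. The following holds for almost every $s\in I_0$. Let $X$ be a prime piece, and let $\CG\subset\BN$ be a set of positive lower density along which all limits of $X$ belong to $\CK$. Then there are $i_k\in\CG$, $i_k\to\infty$, such that $X_{i_k+2}$ is a smooth connected hypersurface which converges smoothly to one of these limits.
\end{prop}

\begin{proof}
Fix an isolating pair, and let $E_i(\delta)$ now denote the union of the exceptional sets of all the slabs. Let $\varrho_\delta(s)$ be the lower density of $\{i:s\in E_{i+1}(\delta)\}$. By Fatou's lemma, $\int\varrho_\delta\leq C\delta^{1/4}$. Hence the infimum of $\varrho_\delta(s)$ over small rational $\delta$ vanishes for almost every $s$. Take $s$ to be ordinary and to have this property for each of the countably many isolating pairs.

Given $X$ and $\CG$, choose $\delta$ such that $\varrho_\delta(s)$ is less than the lower density of $\CG$. By Proposition \ref{prop_tilt}, there are $i_k\in\CG$ with $i_k\to\infty$, and a single slab $(\Sigma,h)$, such that
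\[
X_{i_k}\subset U_{h/4}\qquad\text{and}\qquad s\in S_{i_k+1}(\delta)\setminus E_{i_k+1}(\delta)~.
\]
We may assume that $X_{i_k}\to\Sigma'\in\CK$. As in \S\ref{sec_sheets}, pass to the double cover if $\Sigma$ is one-sided. By (b) and (c), each component of $\Sigma'$ is then a graph over $\Sigma$ with area greater than $\frac34|\Sigma|$.

For each $k$, pick one of the pieces $X'$ given by Proposition \ref{prop_sheet}, together with its Brakke flow. Translate time so that $i_k+1$ becomes $0$. By Lemma \ref{lem_piece}, these flows subconverge to an integral Brakke flow supported in $\Sigma'\times\BR$. At almost every time its multiplicity is locally constant, because its mean curvature is locally square integrable. The multiplicities do not increase in time, and the bound on $\fa_{X'}$ shows that their sum is at most one.

If the limit vanishes for all $t>0$, then $X'$ is empty at time $1$ for large $k$. Otherwise the limit is a static hypersurface of multiplicity one on some interval $(0,t_*)$. Our Brakke flows are limits of smooth flows, so White's local regularity theorem \cite{W2} shows that the convergence is smooth on this interval. Their supports are the sets $X'\times\BR$. Hence $X'$ is a smooth flow which converges smoothly to a component of $\Sigma'$. By continuous dependence on the initial data, this persists on every compact interval of positive times.

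The choice of $X'$ was arbitrary. So, back in $M$, the set $X_{i_k+2}$ is a smooth hypersurface for large $k$. Its components converge smoothly to $\Sigma'$, and each survives for one more unit of time. By Lemma \ref{lem_piece}(iv) there is only one component.
\end{proof}

\subsection{Uniqueness of a stable limit}

\begin{lem}\label{lem_unique}
Let $X$ be an immortal piece of an ordinary level. Suppose that $t_k\to\infty$, and that $X_{t_k}$ is a smooth connected hypersurface which converges smoothly to a stable minimal hypersurface $\Sigma$. Then $X_t$ is smooth for large $t$, and converges smoothly to $\Sigma$ as $t\to\infty$.
\end{lem}

\begin{proof}
All graphs below are taken over $\Sigma$, or over its double cover if it is one-sided. There is an $h_1>0$ such that a flow which starts as a sufficiently $C^2$-small graph remains a graph, with uniform bounds on all derivatives at later times, for as long as it stays in $U_{h_1}$. This follows from short time existence, interior estimates and interpolation.

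Next, two distinct minimal graphs which are sufficiently close to $\Sigma$ in $C^3$ are strictly ordered. If not, the normalized differences of a sequence of such pairs would converge to a non-zero Jacobi field which vanishes somewhere. That contradicts $\lambda_1(\Sigma)\geq0$.

Suppose that the lemma fails. Then there is an $h_2\leq h_1$ such that $X_t$ leaves $U_{h_2}$ after each $t_k$. For $h<h_2$, consider the first time after $t_k$ at which $X_t$ meets $\pl U_h$. Along a subsequence, the hypersurfaces at these times converge smoothly to a graph $\Sigma_h$ with $\max|d|=h$. The limit flow is static by Lemma \ref{lem_piece}(ii), so $\Sigma_h$ is minimal.

For small $h$ these graphs are strictly ordered and disjoint from $\Sigma$. Choose three of them on the same side of $\Sigma$. The middle one is a limit of $X$. So at some time $X_t$ lies strictly between the other two, and by avoidance it stays there. This contradicts $X_{t_k}\to\Sigma$.
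\end{proof}

The smooth hypersurfaces $X_t$ in this lemma are two-sided, since otherwise $s$ would be a local extreme value of $u$. So in the one-sided case the graphs over the double cover are embedded.

\subsection{Proof of Theorem A}

Take $\CK=\CK_0$, which is compact by \S\ref{sec_compact}. Let $s$ satisfy the conclusions of Propositions \ref{prop_limit} and \ref{prop_seq}. By Lemma \ref{lem_piece}(iii), it suffices to treat one prime piece $X$.

Let $0<\gamma<\min\{1,1/C_1\}$. The two propositions give a sequence of times along which $X_t$ is smooth and connected, and converges smoothly to some $\Sigma_\gamma\in\CK_0$ with $\lambda_1(\Sigma_\gamma)\geq-C_1\gamma$. As $\gamma\to0$, the hypersurfaces $\Sigma_\gamma$ subconverge smoothly to a stable minimal hypersurface $\Sigma$. A diagonal sequence of times satisfies the hypothesis of Lemma \ref{lem_unique}. Hence $X_t$ is smooth for large $t$, and converges smoothly to $\Sigma$. \qed

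\subsection{Proof of Theorem B}

Let $\varphi>0$ be the first eigenfunction of $\Sigma$, extended along normal geodesics, and let $\lambda_1=\lambda_1(\Sigma)>0$. The mean curvature vector of $\{|d|=h\varphi\}$ points towards $\Sigma$ and has length $\lambda_1h\varphi+O(h^2)$. So for small $h_0$, the hypersurfaces $\{|d|=h_0e^{-\lambda_1t/2}\varphi\}$ are strict barriers. Put $U=\{|d|<h_0\varphi\}$. If $\Gamma^s_0\subset U$, then $|d|\leq Ce^{-\lambda_1t/2}$ on $\Gamma^s_t$.

By the constancy theorem, every limit of every immortal piece equals $\Sigma$. Apply Proposition \ref{prop_seq} with $\CK=\{\Sigma\}$ and $\CG=\BN$, and then Lemma \ref{lem_unique}, to each prime piece. Neither result restricts the dimension. The exponential decay of all derivatives follows by interpolation. \qed

\appendix

\section{A regularity criterion}

We use the following theorem of Wickramasekera \cite[Theorem 18.1]{Wi}. Let $\CV$ be a stationary integral varifold of codimension one in a Riemannian manifold. Suppose that its regular part is stable, and that it has no classical singularities. Then its singular set is empty if $\dim\CV\leq6$, and discrete if $\dim\CV=7$. Here a \emph{classical singularity} is a point near which the support is a union of three or more $C^{1,\alpha}$ hypersurfaces with boundary, meeting only along their common boundary. By the Hopf boundary lemma, two of them are then transverse.

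The slicing argument below is adapted from Tonegawa and Wickramasekera \cite{ToW}.

\begin{lem}\label{lem_reg}
Let $n\leq6$, and let $\CV$ be a stationary integral $(n+1)$-varifold in $M\times\BR$ with support $\Sigma\times\BR$. Suppose that there is a constant $C$ with the following property. For every $\phi\in C^1_c(M\times(-1,1))$, there are smooth properly embedded hypersurfaces $N_i\subset M\times(-1,1)$ converging to $\CV$ as measures, and Lipschitz functions $\omega_i:N_i\to[0,1]$, such that
\begin{gather}
\int_{N_i}\big(H^2+(1-\omega_i)+|\nabla\omega_i|\big)\to0~,\label{a1}\\
\limsup_i\int_{N_i}\omega_i|A|^2\phi^2\leq\int\big(|\bn\phi|^2+C\phi^2\big)\dd\CV~.\label{a2}
\end{gather}
Then $\Sigma$ is a smooth embedded minimal hypersurface.
\end{lem}

\begin{proof}
By Allard's compactness theorem, $N_i\to\CV$ as varifolds.

\emph{Stability.} Let $\Pi=\nu\otimes\nu$, so that $|\nabla\Pi|^2=2|A|^2$. Let $B$ be a smooth tensor field supported near a regular point of $\CV$. The divergence theorem writes $\int\omega_i\ip{\nabla\Pi}{B}$ as the integral of $\omega_i$ times a continuous function of $(x,z,\Pi)$, with an error bounded by a multiple of $\int(|H|+|\nabla\omega_i|)$. So it converges to $\int\ip{\nabla\Pi}{B}\,\dd\CV$. By duality, the left hand side of \eqref{a2} is at least $\int|A|^2\phi^2\,\dd\CV$ when $\phi$ vanishes near the singular set.

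The multiplicity of $\CV$ is locally constant on the regular part. Take $\phi=\phi_0(x)\psi(z)$, where $\psi$ is fixed and $\phi_0$ has zero normal derivative. This gives
\[
\int_\Sigma\big(|A|^2+\Ric(\nu,\nu)\big)\phi_0^2\leq\int_\Sigma\big(|\nabla\phi_0|^2+C'\phi_0^2\big)
\]
for every $\phi_0$ with compact support in the regular part of $\Sigma$. By the Poincar\'e inequality in $z$, the regular part of $\CV$ is stable in $M\times(-r,r)$ for small $r$.

\emph{Classical singularities.} Suppose that there is one. Its common boundary has dimension $n$. By \eqref{a2}, the measures $\omega_i|A|^2$ subconverge near it to a finite measure. Choose a point of the common boundary at which this measure has finite upper $n$-dimensional density. After rescaling by $1/\rho$ at this point, the integral of $\omega_i|A|^2$ over a fixed ball is $O(\rho)$ for large $i$. So we can take a diagonal sequence, still called $N_i$, which converges to a union of half-hyperplanes, satisfies \eqref{a1} locally, and has $\int\omega_i|A|^2\to0$ locally.

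Choose linear coordinates $(y_1,y_2,x')\in\BR^2\times\BR^n$ such that two of the half-hyperplanes lie in $P_1=\{y_2=0\}$ and $P_2=\{y_1=0\}$. For $k=1,2$, let $\psi_k$ be a cut-off function on the set of hyperplanes which equals $1$ near $P_k$ and has very small support. Put $\xi_k=\omega_i\,\psi_k(TN_i)$. Then $\xi_1\xi_2=0$, and $\int|\nabla\xi_k|\to0$ locally. Hence the limit of the weighted varifolds $\xi_kN_i$ is stationary. By the constancy theorem it is a positive multiple of the whole hyperplane $P_k$.

Let $\beta$ be a cut-off function supported in $B_{1/10}$ which equals $1$ on $B_{1/20}$. Sum $\beta\,(\xi_k-\frac12)_+$ over the fibers of the projection of $N_i$ to $P_k$. The resulting functions on $P_k$ are bounded in $W^{1,1}$, and converge weakly to a positive multiple of $\beta$. By Rellich's theorem they converge in $L^1$. Together with the coarea formula, this shows that for large $i$ there is a small $x'$ with the following property. For both $k=1$ and $k=2$, the slice of $N_i$ by the disk $\{|y|<1\}\times\{x'\}$ contains a point of $B_{1/10}$ at which $\xi_k>\frac12$, and the integral of $|\nabla\xi_k|$ over the slice is less than $\frac14$.

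Along the curve of the slice through that point, $\xi_k>\frac14$. So the curve is almost parallel to the $y_k$-axis, and it runs across the disk. The two curves must intersect. This is impossible, because $N_i$ is embedded and $\xi_1\xi_2=0$.

Wickramasekera's theorem now shows that the singular set of $\CV$ in $M\times(-r,r)$ is discrete. It is invariant under translations in $z$, so it is empty.
\end{proof}

\end{document}
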